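\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}
\title{On Complex Scaling in Non-Relativistic QED\\ at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The complex dilated Hamiltonian of an atom coupled to the quantized radiation field has been studied by renormalization and multiscale methods, which require a small fine-structure constant $\alpha$. We determine its spectrum near the real axis, below the ionization threshold, for every $\alpha$ and without infrared cutoff: it consists of finitely many half-lines, one for each eigenvalue. We deduce the analytic continuation of the resolvent, the limiting absorption principle, and local decay at the rate $t^{-2}$.
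\end{abstract}

\section{Introduction}

A complex dilation turns the continuous spectrum of an atomic Schr\"odinger operator into half-lines in the lower half-plane, and thereby continues the resolvent across the real axis \cite{AC,BC}. The same picture is expected for the dilated Hamiltonian $H_\theta$ of non-relativistic QED. But photons are massless, so every eigenvalue of $H_\theta$ is the end point of continuous spectrum, and Fredholm theory does not apply. Bach, Fr\"ohlich and Sigal overcame this difficulty by iterating the Feshbach map
\begin{equation}\label{eq:FS}
 F_P(H)=PHP-PH\bar P(\bar PH\bar P)^{-1}\bar PHP,\qquad \bar P=1-P,
\end{equation}
with projections $P$ onto ever smaller field energies \cite{BFSa,BFSb}. They constructed resonances and confined the nearby spectrum to cusps. A smooth version of \eqref{eq:FS} was found in \cite{BCFS}. Griesemer and Hasler extended it to non-selfadjoint partitions, with resonances as one of the intended applications \cite{GH}.

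For the standard model at \emph{small} coupling much is now known: absolute continuity of the spectrum under a Golden Rule condition \cite{BFSc}, the existence of resonances \cite{Si,BBP}, and limiting absorption and local decay near the ground state energy \cite{FGS1,FGS2,BF}. At \emph{arbitrary} coupling one knows self-adjointness \cite{Hi,HH}, the localization of the electrons below the ionization threshold $\Sigma$ \cite{Gr}, and the existence of a ground state \cite{GLL,LL}. The closest non-perturbative result on the continuous spectrum is the Mourre theory of \cite{GGM}, which concerns confined, linearly coupled models with regularized infrared behavior. We know of no result that locates the spectrum of $H_\theta$ without a small parameter.

Here we prove such a result, Theorem~\ref{main} below. For every $\alpha$ the spectrum of $H_\theta$ is a union of parallel half-lines. To the left of any $\lambda<\Sigma$, the only ones that come close to the real axis start at the eigenvalues of $H$, and these are finite in number. Theorem~\ref{decay} gives the consequences for $H$ itself. We do not obtain the whole Balslev--Combes picture: whether the end points deeper in the lower half-plane always form a discrete set of eigenvalues remains open.

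In the renormalization analysis, smallness is used to compute the Wick kernels of \eqref{eq:FS} from a Neumann series. We compute instead the Wick kernels of its \emph{inverse},
$$
 F_P(H_\theta-z)^{-1}=P(H_\theta-z)^{-1}P .
$$
They are finite sums of vacuum expectation values of products of full resolvents. The vacuum is dilation invariant, so these resolvents can be rotated back to those of a self-adjoint operator, and then the spectral theorem does the work of the small parameter. The resulting bound is strong enough for the soft photons to be treated by compactness.

Several tools are borrowed. The Wick theorem is that of \cite{BFSb}, and our gauge transformation is a variant of Sigal's \cite{Si}. The weighted estimates follow \cite{CT,Gr}, and the second copy of Fock space is used as in \cite{DG}. Compactness was derived from the pull-through formula, for ground states, in \cite{Ge,GLL}. The maximum principle argument in Section~\ref{sec:real} comes from semiclassical resonance theory \cite{TZ}.

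\section{The Dilated Hamiltonian}

Let $\HH=\wedge^NL^2(\R^3;\mathbb C^2)\otimes\FF$, where $\FF$ is the photon Fock space, with vacuum $\Omega$. A photon variable $k$ includes the polarization, $\omega(k)=|k|$, and
$$
 H_f=\int|k|\,a^*(k)a(k)\,dk,\qquad \phi(g)=\int\big(g(k)a^*(k)+g(k)^*a(k)\big)dk .
$$
The polarization vectors $\mathbf e(k)$ are real, homogeneous of degree zero, and continuous outside a closed null set. The Hamiltonian of the \textbf{standard model} is
\begin{align*}
 H&=\sum_{j=1}^N\Big\{\big(p_j+\phi(G_{x_j})\big)^2+\boldsymbol\sigma_j\cdot\phi(\operatorname{curl}G_{x_j})\Big\}+V+H_f,\\
 G_y(k)&=\sqrt\alpha\,\kappa(|k|)\,|k|^{-1/2}e^{-ik\cdot y}\,\mathbf e(k).
\end{align*}
The number $\alpha\ge0$ is arbitrary. We assume:
\begin{itemize}
\item[(a)] $\kappa$ is real on $(0,\infty)$ and analytic in a sector around this half-line, where $|\kappa(r)|\le C(1+|r|)^{-5}$.
\item[(b)] $V$ is real, permutation symmetric and infinitesimally $p^2$-bounded, and $\theta\mapsto V(e^\theta x)(1+p^2)^{-1}$ extends analytically to a neighborhood of $0$.
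\end{itemize}
Then $H$ is self-adjoint on the domain of $T:=1+p^2+H_f$ \cite{Hi,HH}. Its ionization threshold is
$$
 \Sigma=\lim_{R\to\infty}\inf\big\{\langle\psi,H\psi\rangle:\ \psi\in D(T),\ \|\psi\|=1,\ \psi(x)=0\text{ for }|x|<R\big\}.
$$
Let $U_\theta=e^{i\theta B}$ be the unitary dilation $x\mapsto e^\theta x$, $k\mapsto e^{-\theta}k$. The operators $H_\theta=U_\theta HU_\theta^{-1}$ extend, for small complex $\theta$, to an analytic family of m-sectorial operators on $D(T)$ with $H_\theta^*=H_{\bar\theta}$.

\medskip
\noindent\textbf{Remarks.}
\begin{enumerate}
\item A Gaussian cutoff of any width satisfies (a). Condition (b) holds for atoms and ions with Coulomb interactions, and for molecules whose nuclei have Gaussian charge distributions.
\item The inequality $\inf\sigma(H)<\Sigma$ is the binding condition studied, for all $\alpha$, in \cite{GLL,LL}; see also \cite{Gr}.
\end{enumerate}

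We write $\R_+=[0,\infty)$.

\begin{theorem}\label{main}
Assume (a) and (b), and let $\alpha\ge0$ and $\lambda<\Sigma$. There is an $\eps>0$ such that the following holds for $\theta,\tau\in i(-\eps,\eps)$.
\begin{enumerate}
\item[(i)] $\sigma(H_\theta)+e^{-\theta}\R_+=\sigma(H_\theta)$, and
$$
 \sigma(H_\theta)\cap\{\Re z\le\lambda\}\ \subset\ \sigma(H_\tau)+e^{-\theta}\R_+ .
$$
\item[(ii)] $H$ has finitely many eigenvalues $E_1,\dots,E_n$ in $(-\infty,\lambda]$, each of finite multiplicity. If $\Im\theta>0$, then there is a $\delta>0$ such that, within the set $\{\Re z\le\lambda,\ \Im z>-\delta\}$,
$$
 \sigma(H_\theta)=\bigcup_{j=1}^n\big(E_j+e^{-\theta}\R_+\big).
$$
\end{enumerate}
\end{theorem}

By a \emph{Hermite vector} we mean an electron wave function of the form of a polynomial times $e^{-x^2/2}$. Let $\DD$ be the span of the vectors $\ph\otimes a^*(u_1)\cdots a^*(u_m)\Omega$, where $\ph$ is a Hermite vector and each $u_i$ has the form $|k|^{j-1/2}e^{-|k|}y(k)$, with an integer $j\ge0$ and a bounded $y$ that is homogeneous of degree zero. This space is dense in $\HH$.

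\begin{theorem}\label{decay}
Assume (a) and (b), and let $\alpha\ge0$.
\begin{enumerate}
\item[(i)] Let $s>1/2$, and let $\Delta\subset(-\infty,\Sigma)$ be a compact interval without eigenvalues of $H$. Then $\langle B\rangle^{-s}(H-E\mp i0)^{-1}\langle B\rangle^{-s}$ exists as a norm limit, uniformly for $E\in\Delta$.
\item[(ii)] Let $P_c$ be the projection onto the continuous subspace of $H$. For $\zeta\in C_0^\infty((-\infty,\Sigma))$ and $\ph,\psi\in\DD$,
$$
 |\langle\ph,e^{-itH}\zeta(H)P_c\psi\rangle|\le C(1+|t|)^{-2}.
$$
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item For dilation analytic $\ph,\psi$ and very negative $\Re z$ one has
\begin{equation}\label{eq:AC}
 \langle\ph,(H-z)^{-1}\psi\rangle=\langle U_{\bar\theta}\ph,(H_\theta-z)^{-1}U_\theta\psi\rangle .
\end{equation}
Theorem~\ref{main} thus continues the left side from the upper half-plane across every point below $\Sigma$ that is not an eigenvalue. The proof gives no value for $\delta$.
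\item In Theorem~\ref{decay}(ii) the support of $\zeta$ may contain eigenvalues. The exponent $2$ cannot be raised in general. Already for $\alpha=0$, a photon with wave function $|k|^{-1/2}e^{-|k|}$ produces a spectral density with a corner at the ground state energy.
\end{enumerate}

The proofs are carried out in a gauge with better infrared behavior. Let $Z=e^{i\phi(f)}$, where
$$
 f(x,k)=\sqrt\alpha\,\kappa(|k|)\,|k|^{-1/2}\sum_j\mathbf e(k)\cdot x_j\,e^{-|k|^2|x_j|^2}.
$$
By the symmetry $k\to-k$, the operator $\phi(f)$ commutes with the field operators in $H$. Hence
\begin{equation}\label{eq:K}
 K:=ZHZ^*=\sum_{\nu=1}^{3N}\Pi_\nu^2+\phi(g_0)+V+\|\omega^{1/2}f\|^2+H_f,\qquad \Pi_\nu=p_\nu+\phi(g_\nu).
\end{equation}
Here $g_1,\dots,g_{3N}$ are the components of the vectors $G_{x_j}-\nabla_{x_j}f$, and $g_0=\sum_j\boldsymbol\sigma_j\cdot\operatorname{curl}G_{x_j}-i\omega f$.

We shall dilate electrons and photons by different angles. If $h$ is one of the functions $g_\nu$, $g_\nu^*$, then
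$$
 h^{\tau,\theta}(x,k):=e^{-3\theta/2}h(e^\tau x,e^{-\theta}k)
$$
extends analytically to $|\tau|,|\theta|<\eps$, for small $\eps$, and
\begin{equation}\label{eq:h}
 |h^{\tau,\theta}(x,k)|\le w(k)\min\{1,|k|\jx\}\,e^{3\eps|k||x|},\qquad w(k):=\frac{C}{|k|^{1/2}(1+|k|)^{4}} .
\end{equation}
The minimum appears because $G_{x_j}$ and $\nabla_{x_j}f$ agree at $x_j=0$. If $\tau-\theta$ is real, the exponential factor may be dropped, and for $\nu\ge1$ the bound then also holds for the first $x$-derivatives.

It follows that $Z^{\pm1}$ preserve $D(T)$, and that $K_\theta=U_\theta KU_\theta^{-1}$ has the properties listed above for $H_\theta$. We put $R_\theta(z)=(K_\theta-z)^{-1}$ and denote the dilation of $\Pi_\nu$ by $\Pi_\nu^\theta$. The operator $H$ is also of the form \eqref{eq:K}, with coupling functions that obey \eqref{eq:h} without the minimum. Finally,
\begin{equation}\label{eq:Z}
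 Z^{\pm1}\Big(\ph\otimes\prod_ia^*(u_i)\Omega\Big)=e^{-\|f\|^2/2}\prod_i\big(a^*(u_i)\pm i\langle f,u_i\rangle\big)e^{\pm ia^*(f)}\ph\otimes\Omega .
\end{equation}
Since $\|f^{\theta,\theta}(x,\cdot)\|$ is bounded in $x$, the vectors in $Z^{\pm1}\DD$ are dilation analytic. Their dilates decay like Gaussians in $x$ and satisfy $\|a(k)\psi\|\le C|k|^{-1/2}$.

Both theorems rest on the next lemma, which transfers a resolvent bound from one angle to another.

\begin{lemma}\label{angle}
Given $\lambda<\Sigma$, there is an $\eps>0$ with the following property. Let $|\theta|,|\tau|<\eps$, $\Re z\le\lambda$ and $0<\eta\le1$. Suppose that the half-line $z-e^{-\theta}\R_+$ does not meet $\sigma(K_\tau)$, and that
\begin{equation}\label{eq:hyp}
 \|R_\tau(z-e^{-\theta}s)\|\le\frac{A}{\eta+s}\qquad\text{for all }s\ge0 .
\end{equation}
Then $z\notin\sigma(K_\theta)$ and $\|R_\theta(z)\|\le C_A/\eta$, where $C_A$ is independent of $z$ and $\eta$.
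\end{lemma}

\section{The Change of Angle}

Let $\QQ_\beta$ and $\QQ_\beta'$ be the Hilbert spaces with the norms
$$
 \|\psi\|_\beta:=\|T^{1/2}e^{\beta\jx}\psi\|\qquad\text{and}\qquad\|T^{-1/2}e^{\beta\jx}\psi\| ,
$$
respectively. We first reduce the problem to bounded field energies and finitely many electron states.

\begin{lemma}\label{reduce}
There are $L,M,\beta_0,\eps>0$ and a projection $\chi=\pi\otimes1(H_f\le M)$, where $\ran\pi$ is spanned by finitely many Hermite vectors, such that
$$
 S_\theta(z):=(K_\theta+L\chi-z)^{-1}
$$
exists for $|\theta|<\eps$ and $\Re z\le\lambda$. As a map from $\QQ'_\beta$ to $\QQ_\beta$, $0\le\beta\le\beta_0$, it is analytic in $\theta$ and $z$ and uniformly bounded. The same is true with $H$ in place of $K$.
\end{lemma}

\begin{proof}
Let $1_R$ be the indicator function of $\{|x|\le R\}$. By the IMS formula, $K+C_01_R-\lambda$ is bounded below by a positive constant if $R$ and $C_0$ are large; see the proof of Theorem~1 in \cite{Gr}. Since also $K+C\ge c'T$, a convex combination gives $K+C_01_R-\lambda\ge2cT$ for some $c>0$.

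Let $\pi_n=1(p^2+x^2\le n)$. For every $\gamma>0$ we have $1_R\le2\pi_n+\gamma(1+p^2)$ if $n$ is large. Otherwise there are $u_n$, normalized and weakly convergent to some $u$ in the Sobolev space $H^1$, with $\|1_Ru_n\|^2>2\|\pi_nu_n\|^2+\gamma$. Rellich's theorem then gives $\|1_Ru\|^2\ge2\|u\|^2+\gamma$, which is absurd.

With $\pi=\pi_n$ we get $1_R\le2\chi+(\gamma+M^{-1})T$. Hence $K+2C_0\chi-\lambda\ge cT$ for small $\gamma$ and large $M$. Put $L=2C_0$. Dilation, and conjugation by $e^{\beta\jx}$, change this form by $O(|\theta|+|\beta|)$ relative to $T$, and they do so analytically in $\theta$ and $\beta$. The assertion follows from the Lax--Milgram theorem.
\end{proof}

We decrease $\eps$ so that $12\eps M\le\beta_0$. The resolvent identity gives $R=S+LS\chi S+L^2S\chi R\chi S$. Thus, for $\Re z\le\lambda$ and $z\notin\sigma(K_\theta)$,
\begin{equation}\label{eq:weighted}
 \|R_\theta(z)\|_{\QQ'_\beta\to\QQ_\beta}\le C\big(1+\|\chi R_\theta(z)\chi\|\big),\qquad 0\le\beta\le\beta_0 .
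\end{equation}
The operator on the right is the inverse of the Feshbach map $F_\chi(K_\theta-z)$.

\begin{proof}[Proof of Lemma~\ref{angle}]
Let $\ph,\ph'\in\ran\pi$ be unit vectors, and let $\xi,\xi'\in\ran1(H_f\le M)$ be unit vectors with finitely many photons.

\emph{Step 1: normal ordering.} A \emph{leg} is a photon variable marked as outgoing or incoming. For a leg $k$ let $h_\nu(k)$ denote $g_\nu^{\tau,\theta}(x,k)$ if $k$ is outgoing, and $(g_\nu^*)^{\tau,\theta}(x,k)$ if $k$ is incoming. To a set $I$ of one or two legs we assign the vertex
$$
 W^\tau_{\{k\}}=h_0(k)+\sum_{\nu\ge1}\big(h_\nu(k)\Pi^\tau_\nu+\Pi^\tau_\nu h_\nu(k)\big),\qquad
 W^\tau_{\{k,k'\}}=2\sum_{\nu\ge1}h_\nu(k)h_\nu(k').
$$
For $\tau=\theta$ these are the commutators $[a(k),W]$ and $[W,a^*(k)]$, and their iterates, of $W:=K_\theta-p^2-e^{-\theta}H_f$. Third commutators vanish.

Take outgoing legs $\bk=(k_1,\dots,k_m)$ and incoming legs $\bq=(q_1,\dots,q_n)$. For an ordered partition $(I_1,\dots,I_l)$ of them into sets of one or two legs, let $s_j$ be the total energy of the incoming legs in $I_1,\dots,I_j$ and the outgoing legs in $I_{j+1},\dots,I_l$. Put $R_j=R_\tau(z-e^{-\theta}s_j)$ and
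\begin{equation}\label{eq:kernel}
 F^\tau_{\bk,\bq}(z)=\sum_{(I_1,\dots,I_l)}(-1)^l\big\langle U_{\bar\tau-\bar\theta}(\ph\otimes\Omega),\,R_0W^\tau_{I_1}R_1\cdots W^\tau_{I_l}R_l\,U_{\tau-\theta}(\ph'\otimes\Omega)\big\rangle .
\end{equation}
We claim that, for $\tau=\theta$ and $\Re z$ sufficiently negative,
\begin{multline}\label{eq:wick}
 \langle\ph\otimes\xi,R_\theta(z)\ph'\otimes\xi'\rangle\\
 =\sum_{m,n\ge0}\frac1{m!\,n!}\int\big\langle a(\bk)\xi,\,F^\tau_{\bk,\bq}(z-e^{-\theta}H_f)\,a(\bq)\xi'\big\rangle\,d\bk\,d\bq ,
\end{multline}
where $a(\bk)=a(k_1)\cdots a(k_m)$. The sum is finite, and the integrals converge because $w\in L^2$.

To see this, replace $W$ by $uW$. The forms $p^2+e^{-\theta}H_f+uW-z$ are coercive on $\QQ_0$ for $u=0$ and $u=1$, hence for $u$ in a complex neighborhood of $[0,1]$. Both sides of \eqref{eq:wick} are analytic in $u$ there, so we may assume that $u$ is small and expand in a Neumann series.

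To each term we apply Wick's theorem in the form of \cite[Appendix~A]{BFSb}. It states that a product of Wick polynomials and functions of $H_f$ is the sum, over all selections of creation and annihilation operators, of the following expressions. The selected creation operators are moved to the far left and the selected annihilation operators to the far right. Each shifts the argument of every function of $H_f$ that it passes by its energy. The remaining product is replaced by its vacuum expectation value, with all these arguments shifted further by a number $r$, and then $r$ is set equal to $H_f$.

The factors $W$ from which something was selected become the vertices $W_I^\theta$. Summing over the other factors restores the full resolvents between the vertices. This is \eqref{eq:wick}.

\emph{Step 2: rotation.} Let $d=m+n$, and let $r$ denote the value of $H_f$ in \eqref{eq:wick}. Only variables with $r+\sum|k_i|\le M$ and $r+\sum|q_i|\le M$ contribute. We read the product in \eqref{eq:kernel} from the right, starting in $\QQ_{\beta_0}$, and at each leg $k$ we lower the weight $\beta$ by
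$$
 3\eps|k|+\beta_0/(2d).
$$
The total loss is at most $6\eps M+\beta_0/2\le\beta_0$, so all weights lie in $[0,\beta_0]$. From \eqref{eq:h} and $\min\{1,|k|\jx\}\le(|k|\jx)^{1/4}$ we obtain, with $\beta'$ the lowered weight,
\begin{equation}\label{eq:vertex}
 \|W_I^\tau\|_{\QQ_\beta\to\QQ'_{\beta'}}\le\prod_{k\in I}Cd^{1/4}v(k),\qquad v:=\omega^{1/4}w .
\end{equation}
Note that $v/\omega\in L^2$.

By \eqref{eq:weighted} and \eqref{eq:vertex}, the expression \eqref{eq:kernel} is defined and analytic for $|\tau|<\eps$ when $\Re z$ is sufficiently negative. For real $t$, conjugation by $U_t$ turns $R_\theta$ into $R_{\theta+t}$ and $W_I^\theta$ into $W_I^{\theta+t}$, the legs being mere parameters. So \eqref{eq:kernel} is constant for real $\tau-\theta$, and therefore independent of $\tau$. Thus \eqref{eq:wick} holds for all $|\tau|<\eps$.

\emph{Step 3: the right side of \eqref{eq:wick} is bounded by $C_A/\eta$ whenever \eqref{eq:hyp} holds.} In this step constants may depend on $A$. Since $r+s_j\le2M$, the weighted norm of the $j$th resolvent is at most $C/(\eta+r+s_j)$, by \eqref{eq:weighted}.

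Refine each partition to a total ordering of the $d$ legs. An ordering arises from at most $2^d$ partitions, and each additional factor $(\eta+r+s_j)^{-1}$ is at least $(1+2M)^{-1}$. Hence
$$
 |F^\tau_{\bk,\bq}(z-e^{-\theta}r)|\le C^{d+1}d^{d/4}\prod_{\text{legs}}v(k)\sum_{\text{orderings}}\ \prod_{j=0}^d\frac1{\eta+r+s_j}.
$$
The last sum equals
$$
 \int_0^\infty e^{-t(\eta+r)}\prod_{\text{legs}}\frac{1-e^{-t|k|}}{|k|}\,dt .
$$
Indeed, write the $j$th factor as $\int_0^\infty e^{-u_j(\eta+r+s_j)}du_j$ and put $t=\sum u_j$. After the sum over orderings, each leg has an independent time $t'\in[0,t]$, and it contributes $e^{-t'|k|}$ or $e^{-(t-t')|k|}$.

Let $b_t=1-e^{-t\omega}$ and $v_t=b_tv/\omega$. Let $|\xi|$ be obtained from $\xi$ by taking absolute values of the wave functions. The right side of \eqref{eq:wick} is now bounded by
\begin{equation}\label{eq:major}
 \int_0^\infty e^{-\eta t}\sum_{m,n}\frac{C^{d+1}d^{d/4}}{m!\,n!}\,\big\|e^{-tH_f/2}a(v_t)^m|\xi|\big\|\,\big\|e^{-tH_f/2}a(v_t)^n|\xi'|\big\|\,dt .
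\end{equation}
Inserting $1=b_t+e^{-t\omega}$ for each photon shows that, for every $\xi\in\FF$,
$$
 \sum_m\frac1{m!}\int\prod_{i=1}^mb_t(k_i)\,\|e^{-tH_f/2}a(\bk)\xi\|^2d\bk=\|\xi\|^2 .
$$
So the Schwarz inequality gives
\begin{equation}\label{eq:am}
 \|e^{-tH_f/2}a(v_t)^m\|\le\sqrt{m!}\ \|b_t^{1/2}v/\omega\|^m\le\sqrt{m!}\ \|v/\omega\|^m .
\end{equation}
Since $m!\,n!\ge2^{-d}d!$, the expression \eqref{eq:major} is at most
$$
 \frac1\eta\sum_{d\ge0}\frac{C^{d+1}d^{d/4}}{\sqrt{d!}} ,
$$
and this series converges however large $C$ is.

\emph{Step 4: conclusion.} Each point $z_t=z-e^{-\theta}t$, $t\ge0$, satisfies \eqref{eq:hyp} with the same $A$ and $\eta$. Let $t_0\ge0$ be minimal such that $z_t\notin\sigma(K_\theta)$ for all $t>t_0$. Both sides of \eqref{eq:wick}, evaluated at $z_t$, are analytic in $t>t_0$. They agree for large $t$, hence for all $t>t_0$.

Since $\pi$ has finite rank, Step~3 and \eqref{eq:weighted} give $\|R_\theta(z_t)\|\le C_A/\eta$ for $t>t_0$. Therefore $z_{t_0}$ is in the resolvent set, with the same bound, and $t_0=0$.
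\end{proof}

\section{The Soft Photons}

From now on $\theta\in i(-\eps,\eps)$. Let $W(k)$ be the vertex with one outgoing leg and $\tau=\theta$. By \eqref{eq:h},
\begin{equation}\label{eq:Wk}
 \|W(k)\|_{\QQ_{\beta_0}\to\QQ'_{\beta_0/2}}\le C\min\{1,|k|\}\,w(k),
\end{equation}
and $W(k)$ is continuous in this norm outside a null set. If $\psi\in D(T)$ and $(K_\theta-z)\psi\in\QQ_0$, then the pull-through formula
\begin{equation}\label{eq:pull}
 a(k)\psi=R_\theta(z-e^{-\theta}|k|)\big\{a(k)(K_\theta-z)\psi-W(k)\psi\big\}
\end{equation}
holds for almost every $k$ for which the resolvent exists. It is obtained by testing against $a^*(u)\ph$, where $\ph\in D(T)$ has finitely many photons. Such $\ph$ form a core of $K_\theta^*$.

For a set $X$ of photon variables let $J_X:\HH\to\HH\otimes\FF$ be the isometry that moves the photons in $X$ to the second factor and leaves the others in the first. Put
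$$
 \hat K=K_\theta\otimes1+e^{-\theta}\,1\otimes H_f,\qquad \hat T=T\otimes1+1\otimes H_f .
$$
If $\Phi$ is a field operator, then $J_X\Phi=(\Phi\otimes1+\Phi_X)J_X$. Here $\Phi_X$ is the part of $\Phi$ with photon variables in $X$, acting on the second factor, minus the same part acting on the first. For $\Pi=\Pi_\nu^\theta=e^{-\theta}p_\nu+\Phi$ it follows that
$$
 J_X\Pi^2-\Pi^2J_X=\Phi_X(J_X\Pi+\Pi J_X)-ie^{-\theta}(\partial_\nu\Phi)_XJ_X .
$$
Consequently
\begin{align}
 |\langle\Xi,(J_XK_\theta-\hat KJ_X)\psi\rangle|&\le C\|\psi\|_0\sum_\Phi\|\Phi_X^*\Xi\|\label{eq:J1}\\
 &\le C\|1_X(1+\omega^{-1/2})w\|\,\|\psi\|_0\,\|\hat T^{1/2}\Xi\|.\label{eq:J2}
\end{align}
The sum runs over finitely many field operators whose coefficients obey \eqref{eq:h} without the exponential. The bound \eqref{eq:J2} holds for $H_\theta$ as well.

\begin{lemma}\label{rays}
The spectra of $K_\theta$ and $H_\theta$ are invariant under translation by $e^{-\theta}s$, $s>0$.
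\end{lemma}

\begin{proof}
Let $z\in\sigma(K_\theta)$, and suppose that $z'=z+e^{-\theta}s$ is in the resolvent set. Passing to $\bar\theta$ and $\bar z$ if necessary, we find, for every $\gamma>0$, a unit vector $\ph$ with $\|(K_\theta-z)^*\ph\|\le\gamma$.

Let $X$ be a thin shell around $|k|=s$, let $u$ be normalized with support in $X$, and put $\Xi=\ph\otimes a^*(u)\Omega$. As the width of $X$ tends to zero, $\|J_X^*\Xi\|\to1$ and $\|(\hat K-z')^*\Xi\|\le\gamma+o(1)$. Applying \eqref{eq:J2} to $\psi=R_\theta(z')J_X^*\Xi$ gives $\|J_X^*\Xi\|^2\le C\gamma+o(1)$, with $C$ independent of $\gamma$. This is a contradiction. The proof for $H_\theta$ is the same.
\end{proof}

We call $E\in\mathbb C$ a \textbf{regular point} of $K_\theta$ if $\Re E<\lambda$ and, for some $A$,
$$
 E-e^{-\theta}s\notin\sigma(K_\theta),\qquad\|R_\theta(E-e^{-\theta}s)\|\le A/s\qquad\text{for all }s>0 .
$$
Then $\bar E$ is a regular point of $K_\theta^*$. By the Abelian ergodic theorem \cite[Section~VIII.4]{Yo}, the strong limit
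\begin{equation}\label{eq:P}
 P=\lim_{s\downarrow0}\,e^{-\theta}s\,R_\theta(E-e^{-\theta}s)
\end{equation}
exists. It is a projection onto $\NN:=\Ker(K_\theta-E)$, and $P^*$ is a projection onto $\Ker(K_\theta-E)^*$. By \eqref{eq:weighted} and \eqref{eq:Wk}, the operator $Y(k):=-R_\theta(E-e^{-\theta}|k|)W(k)$ satisfies
\begin{equation}\label{eq:Y}
 \|Y(k)\|_{\QQ_{\beta_0}\to\QQ_{\beta_0/2}}\le Cw(k).
\end{equation}
Every $\psi\in\NN$ satisfies $\psi=LS_\theta(E)\chi\psi$, and hence
\begin{equation}\label{eq:eigen}
 \|\psi\|_{\beta_0}\le C\|\psi\|,\qquad a(k)\psi=Y(k)\psi .
\end{equation}
We write $J_\mu$ for $J_X$ with $X=\{|k|<\mu\}$, so that $J_0\psi=\psi\otimes\Omega$.

\begin{lemma}\label{compact}
Let $E$ be a regular point. Then $\dim\NN<\infty$. Moreover, let $0\le\mu_n\to0$, let $\psi_n\in D(T)$ be bounded in $\QQ_{\beta_0}$, and suppose that
\begin{equation}\label{eq:approx}
 (K_\theta-E)\psi_n\to0,\qquad\int_{|k|\ge\mu_n}\|a(k)\psi_n-Y(k)\psi_n\|^2dk\to0 .
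\end{equation}
Then $((1-P)\otimes1)J_{\mu_n}\psi_n\to0$.
\end{lemma}

\begin{proof}
Let $\Xi_n=J_{\mu_n}\psi_n$, and let $\rho_n$ be its reduced density matrix on $\HH$. We first show that every subsequence of $\rho_n$ has a further subsequence that converges in trace norm.

By \eqref{eq:Y} and continuity, $Y$ is square integrable, in the sense of Bochner, with values in the bounded operators from $\QQ_{\beta_0}$ to $\HH$. Given $\gamma>0$, it is therefore within $L^2$-distance $\gamma$ of a finite sum $\sum u_i(k)Y_i$. Let $q$ be the orthogonal projection onto the span of the $u_i$. We have
$$
 (a(k)\otimes1)\Xi_n=1(|k|\ge\mu_n)\,J_{\mu_n}a(k)\psi_n=J_{\mu_n}Y(k)\psi_n+o(1)\quad\text{in }L^2(dk).
$$
With $N_f$ the photon number, it follows that
$$
 \limsup\operatorname{Tr}\rho_nN_f\le C,\qquad \limsup\operatorname{Tr}\rho_n\,d\Gamma(1-q)\le C\gamma^2 .
$$
Also $\operatorname{Tr}\rho_n(p^2+x^2)\le C$. The projection $Q=\pi_j\otimes\Gamma(q)1(N_f\le j)$ has finite rank, and
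$$
 1-Q\le d\Gamma(1-q)+(p^2+x^2+N_f)/j .
$$
So $\limsup\operatorname{Tr}\rho_n(1-Q)$ can be made arbitrarily small, which proves the claim. By \eqref{eq:eigen}, the claim applies with $\mu_n=0$ to any orthonormal sequence in $\NN$. Hence $\dim\NN<\infty$.

Next, by \eqref{eq:J2} and \eqref{eq:approx},
\begin{equation}\label{eq:hat}
 \hat T^{-1/2}(\hat K-E)\Xi_n\to0 .
\end{equation}
Fix $s>0$. By regularity and \eqref{eq:weighted}, the operator $R_\theta(E-e^{-\theta}u)(T+u)^{1/2}$ is bounded uniformly in $u\ge s$. So the part of $\Xi_n$ on which $1\otimes H_f\ge s$ tends to zero. On the remaining part, $\hat K$ differs from $K_\theta\otimes1$ by at most $s$. Since $s$ is arbitrary, \eqref{eq:hat} implies that $\langle\ph,\rho_n\ph\rangle\to0$ for every $\ph\in\ran(K_\theta-E)^*$. Thus every limit point of $\rho_n$ has its range in $\NN$, and the distance from $\Xi_n$ to $\NN\otimes\FF$ tends to zero.
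\end{proof}

For $0<\gamma<\pi/2$ and $r>0$ let
$$
 \Gamma_{\gamma,r}=\big\{z:\ 0<|z-E|<r,\ |\arg e^\theta(z-E)|\ge\gamma\big\}.
$$

\begin{lemma}\label{cone}
Let $E$ be a regular point. If $E\in\sigma(K_\theta)$, then $E$ is an eigenvalue. For every $\gamma$ there are $r,C>0$ such that the resolvent below exists and
\begin{equation}\label{eq:cone}
 \|R_\theta(z-e^{-\theta}s)\|\le\frac C{|z-E|+s},\qquad z\in\Gamma_{\gamma,r},\ s\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider numbers $0<r_n\to0$, points $z_n$ with $|z_n-E|\le r_n$, and unit vectors $\ph_n$ with $\|(K_\theta-z_n)\ph_n\|=o(r_n)$. With $S=S_\theta(z_n)$ put
$$
 \psi_n:=LS\chi\ph_n=\ph_n-S(K_\theta-z_n)\ph_n .
$$
Then $\|\psi_n\|\to1$, the sequence $\psi_n$ is bounded in $\QQ_{\beta_0}$, and
$$
 (K_\theta-z_n)\psi_n=L\chi S(K_\theta-z_n)\ph_n=o(r_n)\quad\text{in }\QQ_0 .
$$
In particular $\|(K_\theta-E)\psi_n\|_0\le Cr_n$. Choose $\mu_n=r_n^{3/5}$. By \eqref{eq:pull} with $z=E$, the integral in \eqref{eq:approx} is at most
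$$
 A^2\mu_n^{-3}\|H_f^{1/2}(K_\theta-E)\psi_n\|^2\le Cr_n^{1/5}.
$$
Lemma~\ref{compact} now shows that
\begin{equation}\label{eq:one}
 \|(P\otimes1)J_{\mu_n}\psi_n\|\to1 .
\end{equation}
If $E\in\sigma(K_\theta)$, then $E$ is a boundary point of the spectrum, so such sequences exist with $z_n=E$. Hence $P\ne0$. This proves the first assertion.

We next claim that, for some $c,r>0$,
\begin{equation}\label{eq:lower}
 \|(K_\theta-z)\ph\|\ge c\,|z-E|\,\|\ph\|,\qquad z\in\Gamma_{\gamma,r},\ \ph\in D(T).
\end{equation}
If not, then sequences as above exist with $|z_n-E|=r_n$ and $|\arg e^\theta(z_n-E)|\ge\gamma$. Let $\tilde\psi\in\ran P^*$, and let $\xi_n\in\FF$ be the partial inner product of $\tilde\psi$ with $J_{\mu_n}\psi_n$.

For $X=\{|k|<\mu\}$ and $\mu\le1$, the coefficients $h$ of the field operators in \eqref{eq:J1} satisfy
$$
 \|1_Xh\|\le C\mu^2\jx,\qquad\|1_X\omega^{-1/2}h\|\le C\mu^{3/2}\jx .
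$$
By \eqref{eq:Y} and \eqref{eq:eigen} for $K_\theta^*$, we have $\|\jx a(k)\tilde\psi\|\le Cw(k)$. Therefore
$$
 \|\Phi_X^*(\tilde\psi\otimes\xi)\|\le C\mu^{3/2}\|(H_f+\mu)^{1/2}\xi\| ,
$$
and \eqref{eq:J1} with $\Xi=\tilde\psi\otimes\xi$ gives
$$
 |\langle\xi,(e^{-\theta}H_f+E-z_n)\xi_n\rangle|\le o(r_n)\|\xi\|+C\mu_n^{3/2}\|(H_f+\mu_n)^{1/2}\xi\| .
$$
Since $|e^{-\theta}u+E-z_n|\ge c(u+r_n)$ for $u\ge0$, we conclude that
$$
 \|\xi_n\|\le o(1)+C\mu_n^2/r_n=o(1)+Cr_n^{1/5}\to0 .
$$
As $P$ has finite rank, this contradicts \eqref{eq:one}. So \eqref{eq:lower} holds.

The set $\Gamma_{\gamma,r}$ is connected and meets the resolvent set. By \eqref{eq:lower} it contains no boundary point of the spectrum, so it lies in the resolvent set. Finally let $z\in\Gamma_{\gamma,r'}$ with $r'=\min\{r/2,r/(4A)\}$. For $s\le r/2$ the point $z-e^{-\theta}s$ lies in $\Gamma_{\gamma,r}$, at distance at least $c(|z-E|+s)$ from $E$. For $s\ge r/2$ we expand the resolvent around $E-e^{-\theta}s$. This gives \eqref{eq:cone} with $r'$ in place of $r$.
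\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the preceding lemmas with a slightly larger $\lambda$. By Lemma~\ref{gauge} below, it suffices to prove the inclusion in (i), and part (ii), for $K$.

(i) The equality is Lemma~\ref{rays}. If $z\notin\sigma(K_\tau)+e^{-\theta}\R_+$, then the half-line $z-e^{-\theta}\R_+$ avoids $\sigma(K_\tau)$. By continuity and sectoriality, \eqref{eq:hyp} holds with $\eta=1$ and some $A$. So $z\notin\sigma(K_\theta)$, by Lemma~\ref{angle}.

(ii) Let $\theta=i\vartheta$ with $\vartheta>0$. By (i) with $\tau=0$, there is no spectrum in $\{\Re z\le\lambda,\ \Im z>0\}$. Let $E\le\lambda$ be real and let $z=E-e^{-\theta}\eta$. Since $K$ is self-adjoint, \eqref{eq:hyp} holds with $\tau=0$ and $A=1/\sin\vartheta$. By Lemma~\ref{angle}, \emph{every real $E\le\lambda$ is a regular point of $K_\theta$}.

We claim that near $E$ the spectrum of $K_\theta$ is contained in $E+e^{-\theta}\R_+$. Take $\tau=\theta\pm2i\gamma$ with $\gamma$ small. Then $E$ is a regular point of $K_\tau$. By Lemma~\ref{cone}, the part of $\sigma(K_\tau)$ in some disc $|z-E|<r$ lies in the closed half-plane
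$$
 \pm\Im e^\theta(z-E)\le0 .
$$
Let $z$ lie in the opposite open half-plane, with $|z-E|<\frac r2\sin\vartheta$. For $s\le r/2$ the point $z-e^{-\theta}s$ stays in that open half-plane and in the disc. For $s\ge r/2$ it has positive imaginary part. So it never meets $\sigma(K_\tau)$, and (i) gives $z\notin\sigma(K_\theta)$. The two signs together exclude all nearby points off the line $E+e^{-\theta}\R$. The points $E-e^{-\theta}s$ with $s>0$ are excluded by regularity. This proves the claim.

With Lemmas~\ref{rays}--\ref{cone} we obtain the following alternative for each real $E\le\lambda$. Either $E$ is in the resolvent set, or it is an eigenvalue of finite multiplicity and the spectrum near $E$ is exactly $E+e^{-\theta}\R_+$. The real part of the spectrum is bounded below, so a finite covering shows that there are finitely many points of the second kind, and it yields $\delta$.

It remains to identify these points. Apply \eqref{eq:AC} for $K$ at $z=E-e^{-\theta}s$, multiply by $e^{-\theta}s$, and let $s\downarrow0$. By \eqref{eq:P} and the spectral theorem,
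\begin{equation}\label{eq:rank}
 \langle\ph,1_{\{E\}}(K)\psi\rangle=\langle U_{\bar\theta}\ph,PU_\theta\psi\rangle .
\end{equation}
The vectors with bounded spectral support for $B$ are dense, and $U_\theta$ maps them onto themselves. Hence $1_{\{E\}}(K)$ and $P$ have the same rank.
\end{proof}

\noindent\textbf{Remark.} Lemmas~\ref{compact} and \ref{cone} allow $E$ to be complex. So every end point of a half-line that is a regular point is an eigenvalue of finite multiplicity, that is, a resonance. Self-adjointness was used to show that real points are regular. We have no substitute for it in the lower half-plane.

\begin{lemma}\label{gauge}
The spectra of $H_\theta$ and $K_\theta$ coincide in $\{\Re z\le\lambda\}$.
\end{lemma}

\begin{proof}
Let $\Re z\le\lambda$ and $z\notin\sigma(K_\theta)$. By Lemma~\ref{rays}, \eqref{eq:hyp} holds with $\tau=\theta$, $\eta=1$ and some $A$.

Steps 1 and 2 of the proof of Lemma~\ref{angle} apply to $H$, with $w$ in place of $d^{1/4}v$. In the resulting formula \eqref{eq:kernel} take $\tau=0$ and insert $Z^*Z$ between all factors. The operator $Z$ commutes with functions of $x$ and of the spins. It turns the resolvent and the operators $\Pi_\nu$ belonging to $H$ into those belonging to $K$. By \eqref{eq:Z}, the two outer vectors remain dilation analytic in $\QQ_{\beta_0}$. We may therefore rotate back to $\tau=\theta$, as in Step~2. This expresses the Wick kernels of $(H_\theta-z)^{-1}$ through $R_\theta$.

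Step 3 now gives \eqref{eq:major} with $\eta=1$, with $v=w$, and without the factor $d^{d/4}$. We have $\|b_t^{1/2}w/\omega\|^2\le C\log(2+t)$. By the first inequality in \eqref{eq:am}, the sum in \eqref{eq:major} is thus at most
$$
 C\Big(\sum_m\frac{(C\log(2+t))^{m/2}}{\sqrt{m!}}\Big)^2\le C'(2+t)^{C'} ,
$$
which is integrable against $e^{-t}$. Step~4 gives $z\notin\sigma(H_\theta)$. The same argument applies with $H$ and $K$ interchanged.
\end{proof}

\section{The Resolvent on the Real Axis}\label{sec:real}

For local decay we need to know that the resolvent is much smaller than \eqref{eq:cone} on vectors that have few soft photons and no component in $\NN$.

\begin{lemma}\label{reduced}
Let $E$ be a regular point. For every $\gamma$ there are $r,C>0$ such that, for $z\in\Gamma_{\gamma,r}$ and $\ph\in\QQ_{\beta_0}$ with $P\ph=0$,
\begin{equation}\label{eq:reduced}
 \|R_\theta(z)\ph\|_{\beta_0}^2\le C\Big(\|\ph\|_{\beta_0}^2+\int\frac{\|a(k)\ph\|^2}{(|z-E|+|k|)^2}\,dk\Big).
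\end{equation}
\end{lemma}

\begin{proof}
If not, there are $z_n\to E$ in $\Gamma_{\gamma,r}$ and $\ph_n\in\Ker P$ such that the bracket in \eqref{eq:reduced} tends to zero, while $\psi_n=R_\theta(z_n)\ph_n$ satisfies $\|\psi_n\|_{\beta_0}=1$. Then $(K_\theta-E)\psi_n\to0$.

By \eqref{eq:weighted}, \eqref{eq:Wk}, \eqref{eq:cone} and dominated convergence,
$$
 -R_\theta(z_n-e^{-\theta}|k|)W(k)\to Y(k)\quad\text{in }L^2(dk).
$$
So \eqref{eq:pull} and \eqref{eq:cone} give \eqref{eq:approx} with $\mu_n=0$. Since $P\psi_n=0$, Lemma~\ref{compact} shows that $\psi_n\to0$ in $\HH$. But then $\psi_n=S_\theta(z_n)(\ph_n+L\chi\psi_n)\to0$ in $\QQ_{\beta_0}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Choose $\lambda<\Sigma$ above $\Delta$ and above the support of $\zeta$. Fix $\theta=i\vartheta$ with $0<\vartheta<\min\{\eps,1\}$, and put $F(z)=\langle\ph,(H-z)^{-1}\psi\rangle$ for $\Im z>0$.

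(i) By Theorem~\ref{main}, $(H_\theta-z)^{-1}$ is bounded within some distance $3a<1$ of $\Delta$. Let $b\ge1/a$, and let $\ph,\psi$ be unit vectors in $\ran1(|B|\le b)$. By \eqref{eq:AC}, $F$ extends to this neighborhood with $|F|\le Ce^{2b}$. Also $|F|\le b$ for $\Im z\ge1/b$. For real $E$ within distance $a$ of $\Delta$, consider
$$
 F(E+u)\exp\big(-2bu^2/a^2-4ibu/a\big)
$$
on the rectangle $|\Re u|\le a$, $-a\le\Im u\le1/b$. On the bottom and on the sides the exponential factor is at most $Ce^{-2b}$, and on the top it is at most $C$. The maximum principle gives $|F(E+iy)|\le Cb$ for $|y|\le1/b$. With Cauchy's estimate we obtain $|F|\le Cb$ and $|F'|\le Cb^2$ on $\Delta+i(0,1]$. Taking $\ph=\psi$ shows that $\|(H-E\mp iy)^{-1}\psi\|^2\le Cb/y$ there.

Now let $\ph\in\ran1(|B|\le b)$ and $\psi\in\ran1(|B|\le b')$ be unit vectors, with $b,b'\ge1/a$. Then
$$
 |F'(E+iy)|\le C\min\big\{(b+b')^2,\ \sqrt{bb'}/y\big\}.
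$$
Integration from $y=1$ gives $|F(E+iy)|\le C\sqrt{bb'}\log(b+b')$. Decompose $\langle B\rangle^{-s}(H-z)^{-1}\langle B\rangle^{-s}$ on both sides into dyadic spectral intervals of $|B|$. For $s>1/2$ the double series converges in norm, uniformly on $\Delta+i(0,1]$, and each term is Lipschitz continuous in $z$. This proves (i) for limits from above. The other case follows by taking adjoints.

(ii) By Theorem~\ref{main} and Stone's formula, the measure $\langle\ph,1_{du}(H)P_c\psi\rangle$ has a density $\varrho(u)$ below $\lambda$ that is real analytic away from the eigenvalues. Using a partition of unity, we may assume that $\zeta$ is supported close to one eigenvalue $E$.

Let $\psi_0=(1-P)U_\theta Z\psi$ and $\ph_0=(1-P^*)U_{\bar\theta}Z\ph$. By \eqref{eq:Z}, \eqref{eq:Y} and \eqref{eq:eigen}, we have $\psi_0\in\QQ_{\beta_0}$ and $\|a(k)\psi_0\|\le C|k|^{-1/2}$, and likewise for $\ph_0$. By \eqref{eq:rank},
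$$
 F_0(z):=F(z)-\frac{\langle\ph,1_{\{E\}}(H)\psi\rangle}{E-z}=\langle\ph_0,R_\theta(z)\psi_0\rangle .
$$
Let $\Im z\ge0$, and let $\rho=|z-E|>0$ be small. Then $z\in\Gamma_{\vartheta/2,r}$. For $\psi_1=R_\theta(z)\psi_0$, Lemma~\ref{reduced} gives $\|\psi_1\|^2_{\beta_0}\le C|\log\rho|$. So \eqref{eq:pull} gives
$$
 \|a(k)\psi_1\|\le C\,\frac{|k|^{-1/2}+|k|^{1/2}|\log\rho|^{1/2}}{\rho+|k|},\qquad|k|\le1 .
$$
A second application of Lemma~\ref{reduced} yields $\|R_\theta(z)^2\psi_0\|\le C/\rho$. The same bound holds for $(R_\theta(z)^*)^2\ph_0$. Hence $|F_0'''(z)|\le C\rho^{-2}$.

We integrate this bound along rays and along semicircles around $E$. This gives $|F_0''|\le C/\rho$ and $|F_0'|\le C|\log\rho|$. It also shows that $F_0$ is continuous at $E$, and that $F_0'(E+u)-F_0'(E-u)$ is bounded for small real $u$.

Now $2\pi i\varrho$ is $F_0$ minus the complex conjugate of the same function with $\ph$ and $\psi$ interchanged. So $\zeta\varrho$ is absolutely continuous, and $h(u):=(\zeta\varrho)'(E+u)$ satisfies
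$$
 |h'(u)|\le C|u|^{-1},\qquad|h''(u)|\le C|u|^{-2},\qquad|h(u)-h(-u)|\le C .
$$
With $d=\pi/|t|$,
$$
 4|t|\,\Big|\int e^{-itu}\zeta(u)\varrho(u)\,du\Big|\le\int|h(u+d)-2h(u)+h(u-d)|\,du .
$$
For $|u|\ge2d$ the integrand is at most $Cd^2/u^2$. For $|u|\le2d$ we subtract the constant $h(d)$ from $h$ and use that $|h(u)-h(d)|\le C(1+|\log(|u|/d)|)$. Both regions contribute $O(d)$, which proves (ii).
\end{proof}

\end{document}
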